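\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Richardson's law in multifractal turbulence]{Richardson's Law and Invariance Principle for Scalar Fields in Multifractal Turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the moments of pair dispersion, up to constants and uniformly in the molecular diffusivity, for a class of stationary, incompressible, intermittent synthetic velocity fields. Their eddies are swept by larger eddies and live for an arbitrary fixed multiple of their turnover time. If $\zeta_q$ are the exponents of the velocity structure functions, then the $p$-th moment of the separation grows with the exponent $q$ that solves $q-\zeta_q=p$, as the multifractal theory predicts. In particular, Richardson's exponent $3$ is equivalent to Kolmogorov's $\zeta_3=1$. We also prove that passive scalars converge to a unique dissipative limit, with no condition on the relative size of the viscous and diffusive cutoffs.
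\end{abstract}

\maketitle

\section{Introduction}

According to Richardson's law \cite{Ri}, the separation $x(t)$ of two nearby tracers in a turbulent flow forgets its initial value and grows as
\begin{equation}\label{rich}
\IE|x(t)|^2\sim t^3 .
\end{equation}
The textbook derivation assumes that velocity increments are self-similar with exponent $1/3$. Real turbulence is intermittent: the structure functions
\[
S_q(x)=\IE|u(t,x)-u(t,0)|^q\sim|x|^{\zeta_q}
\]
have strictly concave exponents, and only $\zeta_3=1$ is tied to an exact law \cite{Fr}. Novikov \cite{No} argued that (\ref{rich}) nevertheless receives no correction. Boffetta, Celani, Crisanti and Vulpiani \cite{BCCV} derived from the multifractal model, and tested in synthetic flows, a prediction for all moments. It can be written as
\begin{equation}\label{bridge}
\IE|x(t)|^p\sim t^{\,q},\qquad\hbox{where}\quad q-\zeta_q=p .
\end{equation}
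This paper proves (\ref{bridge}) for a class of velocity fields defined by four structural conditions (Theorems \ref{thm1} and \ref{thm2}). It also proves an invariance principle for the scalar fields that they transport (Theorem \ref{thm3}). The class realizes every concave $\zeta_q$ with $\zeta_0=0$ and slopes in a compact subset of $(0,1)$ (Theorem \ref{thm4}).

The rigorous results that we know on Richardson's law concern a single scaling exponent. For the white-in-time Kraichnan model see \cite{LR}, \cite{DGP}. Fannjiang \cite{Fa} considered fields with increments of size $r^{\alpha-1}$ and correlation times $r^{2\beta}$ at scale $r$. He proved convergence to the Kraichnan model for $\alpha+2\beta>2$, under restrictions on the viscous cutoff. Kolmogorov's exponents lie on the boundary $\alpha+2\beta=2$, where lifetimes are comparable to turnover times, and there he obtained (\ref{rich}) from a postulate of self-similarity. He also asked whether the scalar dissipates when there is no viscous cutoff. Hess-Childs and Rowan \cite{HR} proved (\ref{rich}) for a deterministic field and a distinguished initial time. Luongo and Pappalettera \cite{LP} proved selection, dissipation and separation estimates for Gaussian Ornstein--Uhlenbeck fields, under conditions on the decorrelation rates.

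The closest work is that of Fefferman and Mayboroda \cite{FM}. They proved (\ref{rich}) and anomalous dissipation at small Kubo number for a non-intermittent random field, whose eddies are renewed and are carried by the larger ones. We take this mechanism of renewal and sweeping from them and from \cite{JM}; sweeping is also built into the construction of \cite{AV}. Intermittent fields are studied numerically in \cite{BCCV}, \cite{JM}, and in a one-dimensional white-in-time model in \cite{CT}. To our knowledge (\ref{bridge}) has not been proved for any intermittent field.

We now describe the class. Let $d\ge2$. We sort the eddies by turnover time, generation $n\ge0$ having turnover time $2^{-n}$. The state of the flow is a sequence $\omega=(\omega_0,\omega_1,\dots)$ of independent elements of standard probability spaces, with law $\mu=\bigotimes\mu_n$. We write $\IE_n$ for the conditional expectation given $\omega_{<n}=(\omega_0,\dots,\omega_{n-1})$.

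The state changes in two ways. First, it follows a measurable $\mu$-preserving flow $(\sigma_t)_{t\in\IR}$ such that $(\sigma_t\omega)_{<n}$ depends only on $\omega_{<n}$. Second, $\omega_n$ is replaced by an independent sample whenever a Poisson clock of rate $a2^n$ rings. The clocks are independent. The constant $a>0$, the inverse Kubo number, is arbitrary. These rules define consistent processes $\omega_{<n}(t)$, and hence a stationary Markov process $\omega(t)$ with marginal $\mu$.

Generation $n$ has a local \emph{eddy size} $r_n(x,\omega_{<n})>0$, with $r_0$ constant, and a divergence-free velocity $u_n(x,\omega_{\le n})$ on $\IR^d$. The velocity field is
\[
u(t,x)=\sum_{n\ge0}u_n(x,\omega(t)),
\]
and $u_{<n}$, $u_{\ge n}$ denote partial sums. We call $u$ \emph{admissible} if the joint law of the space-time fields $(r_n,u_n)_{n\geq0}$ is invariant under spatial translations and the following conditions hold, with constants $K\ge1$ and $0<\lambda_-\le\lambda_+<1/2$.
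\begin{itemize}
\item[(A1)] \emph{Sizes.} $\lambda_-\le r_{n+1}/r_n\le\lambda_+$ and $|\nabla r_n|\le K$.
\item[(A2)] \emph{Speeds.} $|u_n|\le K2^nr_n$ and $|\nabla u_n|\le K2^n$.
\item[(A3)] \emph{Sweeping.} The functions $r_n(x,\sigma_t\omega)$ and $u_n(x,\sigma_t\omega)$ are Lipschitz in $(t,x)$. With $\cL_n=\partial_t+u_{<n}\cdot\nabla$,
\[
|\cL_nr_n|\le K2^nr_n,\qquad|\cL_nu_n|\le K4^nr_n .
\]
\item[(A4)] \emph{Randomness.} $\IE_nu_n=0$, $\ \IE_n[u_n(x)\otimes u_n(x)]\ge K^{-1}4^nr_n(x)^2\,\mathbb I$, and
\[
\IE_n[u_n(x)\otimes u_n(y)]=0\quad\hbox{if}\quad|x-y|>Kr_n(x).
\]
\end{itemize}
The intermittency is carried by the multipliers $r_{n+1}/r_n$. They need not be independent or close to constant. Their bounds confine the local H\"older exponent of $u$ to a compact subinterval of $(0,1)$. The choice $r_n=2^{-n/2\beta}$ gives the scaling of the boundary $\alpha+2\beta=2$ of \cite{Fa}, and $r_n=2^{-3n/2}$ gives Kolmogorov's.

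For a molecular diffusivity $\kappa>0$ the two tracers solve
\[
dX_t=u(t,X_t)\,dt+\sqrt\kappa\,dw_1,\qquad dY_t=u(t,Y_t)\,dt+\sqrt\kappa\,dw_2,
\]
with independent Brownian motions $w_1,w_2$. We put $X_0=0$, $Y_0=x_0$ and $x(t)=Y_t-X_t$. The symbol $\IE$ averages over both the velocity and the Brownian motions. The scalar field $T^{N,\kappa}$ with viscous cutoff $N\le\infty$ solves
\begin{equation}\label{ad}
\partial_tT+u_{<N}\cdot\nabla T=\frac\kappa2\Delta T,\qquad T|_{t=0}=T_0\in L^2(\IR^d).
\end{equation}
Here $\kappa=0$ is allowed if $N<\infty$. We write $T^\kappa=T^{\infty,\kappa}$.

Section 2 states and discusses the results. Section 3 sets up the equation for the pair density conditioned on the present state of the flow. Sections 4--7 prove the four theorems in turn. The main estimate, Proposition \ref{key}, uses a perturbed test function as in \cite{Ku}, \cite{Fa}. Its small parameter is the length of the time interval on which we test, so the model itself need not have one. The estimate is of the hypocoercive type familiar from kinetic theory \cite{DMS}, \cite{AAMN}. We combine it with Nash's argument \cite{Na} in Section 4, and with a flux estimate modeled on \cite{CET}, \cite{CCFS} in Section 6.

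\section{Main Theorems and Interpretation}

Throughout, $u$ is admissible. Constants $c,C>0$ depend only on $d,a,K,\lambda_\pm,r_0$ and the orders of the moments involved, unless we say otherwise. We write $A\asymp B$ for $cB\le A\le CB$.

\begin{theorem}\label{thm1}
Let $p\ge1$. For all $\kappa>0$, $x_0\in\IR^d$, $n\ge0$ and $2^{-n-1}\le t\le2^{-n}$,
\[
\IE|x(t)|^p\asymp|x_0|^p+(\kappa t)^{p/2}+\IE\, r_n^p .
\]
\end{theorem}

\begin{remark}
The proof uses the lower bound in {\rm(A4)} only at points where $2^nr_n^2\ge\kappa$. Thus the theorem survives if the eddies whose P\'eclet number is below one are suppressed, subject to the other conditions. It covers the whole inertial-convective range.
\end{remark}

For $x_0=0$ let $D_p(t)=\lim_{\kappa\to0}\IE|x(t)|^p$. The limit exists by Theorem \ref{thm3} below. Define
\[
\alpha_p=\liminf_{t\to0}\frac{\log D_p(t)}{\log t},\qquad
\zeta_q=\liminf_{x\to0}\frac{\log S_q(x)}{\log|x|},\qquad p,q\ge1 .
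\]

\begin{theorem}\label{thm2}
Let $p\ge1$.
\begin{itemize}
\item[(i)] The exponent $\alpha_p$ is the unique $q\geq 1$ with $q-\zeta_q=p$. In particular, $\alpha_2=3$ if and only if $\zeta_3=1$.
\item[(ii)] Suppose that $\IE_n(r_{n+1}/r_n)^p=2^{-q}$ for all $n$. Then, for small $|x|$ and $0<t\le1$,
\[
S_q(x)\asymp|x|^{q-p},\qquad D_p(t)\asymp t^q .
\]
\end{itemize}
\end{theorem}

Part (ii) applies to every $p$ when the law of $r_{n+1}/r_n$ given $\omega_{<n}$ is fixed. The case $p=2$, $q=3$ has a physical meaning. An eddy of generation $n$ has speed of order $2^nr_n$, so its dimensional energy flux is $\epsilon_n=8^nr_n^2$. The cascade conserves this flux in the mean when $\epsilon_n$ is a martingale.

\begin{cor}\label{cor1}
If $\IE_n\epsilon_{n+1}=\epsilon_n$ for all $n$, then $S_3(x)\asymp|x|$ for small $|x|$, and
\[
\IE|x(t)|^2\asymp|x_0|^2+\kappa t+t^3\qquad\hbox{for all }\ \kappa>0,\ x_0\in\IR^d,\ 0<t\le1 .
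\]
\end{cor}

So intermittency does not change Richardson's law even by a logarithm. The same is true of the $4/3$-law in the averaged form $D_2(t)/t\asymp D_2(t)^{2/3}$.

\begin{theorem}\label{thm3}
For every $T_0\in L^2(\IR^d)$ there is a field $T_t$, determined by the history of the flow up to time $t$, such that the following hold for every $t\geq0$.
\begin{itemize}
\item[(i)] For every $\theta\in L^2(\IR^d)$, $\ \IE\lan T^{N,\kappa}_t-T_t,\theta\ran^2\to0$ as $(N,\kappa)\to(\infty,0)$ in any manner.
\item[(ii)] $\IE\|T^\kappa_t-T_t\|_2^2\to0$ as $\kappa\to0$.
\end{itemize}
Moreover, for $x_0=0$ the separation $x(t)$ converges in law, with all its moments, as $\kappa\to0$.
\end{theorem}

For general H\"older fields, vanishing diffusivity need not select a limit \cite{CCS}.

\begin{cor}\label{cor2}
For every $T_0\ne0$ and every $t>0$,
\[
\|T_0\|_2^2-\IE\|T_t\|_2^2=\lim_{\kappa\to0}\kappa\int_0^t\IE\|\nabla T_s^\kappa\|_2^2\,ds>0 .
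\]
If $T_0\in H^1(\IR^d)$, this quantity is $\asymp D_2(t)\|\nabla T_0\|_2^2$ once $t$ is small, depending on $T_0$.
\end{cor}

For the present class this answers the question of \cite{Fa} on dissipation without a viscous cutoff. The last theorem shows how large the class is.

\begin{theorem}\label{thm4}
Let $d\ge2$ and $a>0$.
\begin{itemize}
\item[(i)] There is an isotropic admissible field, with multipliers that vary in space, such that Corollary \ref{cor1} applies, $D_p(t)\asymp t^{\alpha_p}$ for all $p\ge1$, and $\alpha_p$ is strictly concave.
\item[(ii)] Let $\zeta$ be concave on $[0,\infty)$, with $\zeta(0)=0$ and slopes in a compact subset of $(0,1)$. There is an isotropic admissible field with $\zeta_q=\zeta(q)$ for all $q\ge1$.
\end{itemize}
\end{theorem}

Part (ii) includes the She--L\'ev\^eque exponents $\zeta_q=q/9+2-2(2/3)^{q/3}$ \cite{SL}. In its construction the multipliers fluctuate in time only. In part (i) we have $\alpha_1>3/2$. Under the limit law, therefore, $|x(t)|^2/t^3\to0$ in probability as $t\to0$, although its mean stays bounded below. Richardson's law is then due to rare, violent eddies. For this reason the lower bound has to be proved conditionally on an arbitrary state of the large scales.

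We do not prove that $D_2(t)/t^3$ converges. The assumptions exclude unbounded multipliers, such as log-normal ones, and Gaussian fields. The fields are kinematic, and we make no claim about the Navier--Stokes equations.

\section{Formulation}

After multiplying all $r_n$ by a small constant and enlarging $K$, we may assume $|\nabla r_n|\le1/8$. Since $2\lambda_+<1$, (A1) and (A2) give
\begin{equation}\label{lip}
|\nabla u_{<n}|\le K2^n,\qquad\sum_{k\ge n}|u_k|\le C2^nr_n .
\end{equation}
So $u$ is bounded and H\"older continuous in $x$, and
\begin{equation}\label{rel}
|u_{<k}(x)-u_{<n}(y)|\le C2^n\bigl(|x-y|+r_n(y)\bigr),\qquad n\le k\le\infty .
\end{equation}
The time reversal of $\omega(t)$ follows the flow $\sigma_{-t}$ and has the same renewal rule. With the velocities $-u_n$ it defines another admissible field, which we call the \emph{reversed field}.

Let $z=(x_1,x_2)\in\IR^{2d}$, and let $\cH=L^2(dz\otimes\mu)$, with norm $\|\cdot\|$. Choose parameters $(N_i,\kappa_i)$ as in (\ref{ad}), $i=1,2$, and put $U(z)=(u_{<N_1}(x_1),u_{<N_2}(x_2))$. For $f_0\in\cH$ let $g$ solve
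\[
\partial_tg+U\cdot\nabla g=\tfrac12\textstyle\sum_i\kappa_i\Delta_ig,\qquad g_0=f_0(\cdot,\omega(0)).
\]
Its solution operator is the tensor product of those of (\ref{ad}). Our main object is
\[
f_t(z,\omega)=\IE[g_t(z)\mid\omega(t)=\omega].
\]
If $f_0$ is the density of $(X_0,Y_0,\omega(0))$, then $f_t$ is the density of $(X_t,Y_t,\omega(t))$.

We shall sometimes switch off the clocks of the generations $k<n_0$, which leaves $\mu$ invariant. So we put $a_k=a2^k1_{k\ge n_0}$. Let $P_kf=f-\int f\,d\mu_k$, an orthogonal projection commuting with every $\IE_n$, and let
\[
\cE(f)=\sum_i\kappa_i\|\nabla_if\|^2+2\sum_ka_k\|P_kf\|^2 .
\]
A tilde denotes composition with the flow, as in $\tilde f_t(z,\omega)=f_t(z,\sigma_t\omega)$. This operation preserves the norm and commutes with every $\IE_n$.

\begin{prop}\label{semi}
The maps $f_0\mapsto f_t$ form a strongly continuous semigroup on $\cH$, and
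\begin{equation}\label{energy}
\|f_t\|^2+\int_0^t\cE(f_s)\,ds\le\|f_0\|^2 .
\end{equation}
For every $l$, with $R_l=\sum_{k<l}a_kP_k\IE_lf$, we have in the weak sense
\begin{equation}\label{eq}
\partial_t\IE_l\tilde f+\nabla\cdot\IE_l(\tilde U\tilde f)=\tfrac12\textstyle\sum_i\kappa_i\Delta_i\IE_l\tilde f-\tilde R_l .
\end{equation}
\end{prop}

\begin{proof}
Suppose first that $f_0$ and $U$ depend only on $\omega_{<M}$ for some finite $M$. By time reversal, the law of the past of $\omega_{<M}$ given $\omega(t)$ depends only on $\omega_{<M}(t)$. So the other generations can be ignored.

Without clocks, $\tilde f$ solves the advection-diffusion equation with velocity $\tilde U$. This defines a strongly continuous semigroup. By the usual energy identity and lower semicontinuity, its generator $\mathcal A$ satisfies $-2\lan f,\mathcal Af\ran\ge\sum_i\kappa_i\|\nabla_if\|^2$. A renewal of generation $k$ replaces $f$ by $f-P_kf$. Averaging over the clocks gives the Dyson series for the bounded perturbation $\mathcal A-\sum_{k<M}a_kP_k$. This proves (\ref{energy}), and Duhamel's formula gives (\ref{eq}).

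For $\kappa>0$ the energy estimate gives $\|T_t^{N,\kappa}-T_t^\kappa\|_2^2\le t\kappa^{-1}\|u_{\ge N}\|_\infty^2\|T_0\|_2^2$. The general case therefore follows by approximation and the lower semicontinuity of $\cE$.
\end{proof}

Except in Section 6.2 we take $N_1=N_2=\infty$ and $\kappa_1=\kappa_2=\kappa$. We write $U_{<n}$ and $U_{\ge n}$ for the corresponding parts of $U$. A \emph{finite-energy solution} is a bounded, weakly continuous $f:[0,\infty)\to\cH$ that satisfies (\ref{eq}) for all $l$ and has $\int_0^\infty\cE(f_t)\,dt<\infty$. This notion also makes sense for $\kappa=0$. For such a solution (\ref{eq}) holds in $H^{-1}(\IR^{2d})$ for almost every $\omega$, so it can be tested with compactly supported Lipschitz functions.

We measure regularity on boxes adapted to the local eddy size. Put
\[
\rho_n=r_n+\sqrt{\kappa2^{-n}},\qquad Q_n(z)=B(x_1,\rho_n(x_1))\times B(x_2,\rho_n(x_2)).
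\]
Note that $\lambda_-\le\rho_{n+1}/\rho_n\le1$. Let $3Q$ be the concentric dilation of $Q$, let $\fint$ denote an average, and define
\[
M_nf(z)=\fint_{Q_n(z)}\IE_nf,\qquad
e_n(f)^2=\IE\int\fint_{3Q_n(z)}|f(z')-M_nf(z)|^2\,dz'\,dz .
\]
Since $|\nabla\rho_n|\le1/8$, overlapping boxes have comparable radii. Hence for $g\ge0$,
\begin{equation}\label{fub}
\int\fint_{Q_n(z)}g\,dz\asymp\int\fint_{3Q_n(z)}g\,dz\asymp\int g .
\end{equation}
It follows that $\|M_nf\|+e_n(f)\le C\|f\|$ and $\|f-\IE_nf\|\le Ce_n(f)$. Functions that are smooth in $z$ and depend on finitely many generations are dense in $\cH$. So $M_nf\to f$ and $e_n(f)\to0$ for every $f\in\cH$.

Finally, let
\[
b_n(f)=\|f-\IE_nf\|+2^{-n}\sum_{k<n}a_k\|P_kf\|+\sqrt{\kappa2^{-n}}\,\|\nabla f\| .
\]
The Efron--Stein inequality states that $\|f-\IE_nf\|^2\le\sum_{k\ge n}\|P_kf\|^2$. Together with Young's inequality it gives
\begin{equation}\label{bn}
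2^nb_n(f)^2\le C\cE(f)\quad(n\ge n_0),\qquad
\sum_n2^nb_n(f)^2\le C\cE(f)\quad(\kappa=0,\ n_0=0).
\end{equation}

\section{Proof of Theorem \ref{thm1}}

\subsection{The perturbed test function}

As $\kappa\to0$, the form $\cE$ controls only the dependence of $f$ on $\omega$. We use the equation to turn this into regularity in $z$. The two tracers feel the same velocity on the diagonal, so we first remove a neighborhood of it. This is where $d\ge2$ is used.

\begin{prop}\label{div}
Let $Q$ be the product of two unit balls of $\IR^d$. Let $Q'$ be a concentric product of balls with radii in $[\lambda_-,1]$, and let $\Sigma\subset\IR^{2d}$ be an affine subspace of codimension $d$. For $0<\delta<1/2$ there is $J\in C_c^\infty(2Q;\IR^{2d})$, vanishing within distance $\delta$ of $\Sigma$, such that
\[
\|J\|_{C^2}\le\delta^{-C},\qquad
\Bigl\|\frac{1_{Q'}}{|Q'|}-\frac{1_Q}{|Q|}-\nabla\cdot J\Bigr\|_2\le C\delta^{1/4}.
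\]
\end{prop}

\begin{proof}
Let $Z_0$ and $Z_1$ be independent and uniform on $Q$ and $Q'$, and put $Z_s=(1-s)Z_0+sZ_1$. Let $F$ be the event that this segment stays at distance at least $2\delta$ from $\Sigma$.

Project along $\Sigma$ onto $\IR^d$, so that $\Sigma$ becomes the origin. The projected points have bounded densities, with supports of bounded diameter. The first lies within $\sqrt\delta$ of the origin with probability at most $C\delta^{d/2}$. Otherwise $F$ can fail only if the second lies in a cone of aperture $C\sqrt\delta$ with vertex at the first. Since $d\ge2$, we get $\IP(F^c)\le C\sqrt\delta$.

With a mollifier $\phi_\delta$ of radius $\delta$, put
\[
J(z)=\IE\Bigl[1_F\,(Z_0-Z_1)\int_0^1\phi_\delta(z-Z_s)\,ds\Bigr].
\]
Then $\nabla\cdot J=\IE[1_F(\phi_\delta(\cdot-Z_1)-\phi_\delta(\cdot-Z_0))]$. The error in the statement is therefore bounded by $C$ in $L^\infty$ and by $C\sqrt\delta$ in $L^1$.
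\end{proof}

\begin{prop}\label{key}
There is $C_1$ with the following property. For every $\kappa\ge0$, every finite-energy solution $f$, all $n\ge n_0$, $0<\ep\le1/2$ and $0\le t_1<t_2$,
\[
\int_{t_1}^{t_2}\|(M_{n+1}-M_n)f_t\|^2dt\le\int_{t_1}^{t_2+2^{-n}}\bigl[\ep^2e_n(f_t)^2+\ep^{-C_1}b_n(f_t)^2\bigr]dt .
\]
\end{prop}

\begin{proof}
We compose everything with $\sigma_t$ and drop the tildes. The fields $u_k(t,x)$ and $r_k(t,x)$ then obey (A3), and they obey (A1), (A2), (A4) at every time. Put $G=\IE_nf$. Let $\delta,\eta\in(0,1/2)$ be small parameters, and put $s=\eta2^{-n}$. Let $m$ be the least integer with $2K\lambda_+^m<\delta$, and put $j=n+m$. Note that $2^m\le\lambda_-^{-m}\le\delta^{-C}$.

\emph{Step 1: localization.} Fix $t$, $\omega_{<n}$ and $z^*=(x_1^*,x_2^*)$. Let $Q$ be the box $Q_n(z^*)$ at time $t$, with radii $\varrho_1,\varrho_2$. Let $\xi(\tau)$ be the trajectory of $U_{<n}$ with $\xi(t)=z^*$. For a function $g$ of $z$ write $g^\tau(z)=g(z-\xi(\tau)+z^*)$.

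Let $t\le\tau\le t+s$. By (A3), if $\eta$ is small, the box $3Q_n(\xi(\tau))$ at time $\tau$ contains the translate of $2Q$ centered at $\xi(\tau)$ and has comparable volume. Let $[g]_\tau^2$ be the $\IE_n$-expectation of the average of $|g|^2$ over this box, and put
\begin{align*}
e(\tau)&=[G_\tau-M_nf_\tau(\xi(\tau))]_\tau,\\
b(\tau)&=[f_\tau-G_\tau]_\tau+2^{-n}[R_{j+1}]_\tau+\sqrt{\kappa2^{-n}}\,[\nabla f_\tau]_\tau,\\
\bar e&=\fint_t^{t+s}e(\tau)\,d\tau,\qquad\bar b=b(t)+b(t+s)+\fint_t^{t+s}b(\tau)\,d\tau .
\end{align*}

We use the normalized coordinates $(x_i-x_i^*)/\varrho_i$. Let $J=(J_1,J_2)$ be given by Proposition \ref{div}, with $\Sigma$ the diagonal and any allowed $Q'$. On the support of $J$, whatever the value of $\omega_{\ge n}$,
\begin{equation}\label{apart}
|x_1-x_2|\ge\delta\max(\varrho_1,\varrho_2)>Kr_j(t,x_i),\qquad i=1,2,
\end{equation}
because $r_j(t,x_i)\le2\lambda_+^m\varrho_i$. Fix $i$ and let $\psi=\varrho_i\nabla_i\cdot J_i$. We claim that
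\begin{equation}\label{claim}
\frac1{|Q|}\Bigl|\int G_t\psi\,dz\Bigr|\le\delta^{-C}\bigl(\eta^c\,\bar e+\eta^{-1}\bar b\bigr).
\end{equation}

Suppose first that $\lambda_-^mr_n(t,x_i^*)\le2\sqrt{\kappa2^{-n}}$. Then $\varrho_i\le\delta^{-C}\sqrt{\kappa2^{-n}}$, and an integration by parts bounds the left side of (\ref{claim}) by $\delta^{-C}b(t)$. From now on we assume the opposite inequality. Then, at time $t$ and on $B(x_i^*,2\varrho_i)$, we have $r_n\ge r_n(t,x_i^*)/2\geq\varrho_i/3$. In particular $2^jr_j^2\ge\kappa$ there.

\emph{Step 2: the corrector.} Let $\Gamma(x)=\IE_n[u_j(t,x)\otimes u_j(t,x)]$. On $B(x_i^*,2\varrho_i)$ we have $\Gamma\ge c4^n\lambda_-^{2m}\varrho_i^2\,\mathbb I$ by (A4), and $|\nabla\Gamma|\le C4^j\varrho_i$ by (A2). Define
\[
\Phi(z)=\varrho_i\,J_i(z)\cdot\Gamma(x_i)^{-1}u_j(t,x_i).
\]
Both $\Phi$ and its gradient in normalized coordinates are bounded by $\delta^{-C}2^{-n}$, and $\IE_n\Phi=0$.

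The $u_k$ are martingale differences, so under $\IE_n$ only $u_j$ is correlated with $\Phi$. By (\ref{apart}) and (A4), its value at the other tracer is not. Hence $\IE_n[U_{\ge n}(t)\Phi]$ has $i$-th component $\varrho_iJ_i$, and its other component vanishes. Taking the divergence gives
\begin{equation}\label{corr}
\IE_n[U_{\ge n}(t)\cdot\nabla\Phi]=\psi .
\end{equation}

Sweeping keeps this identity nearly true for a time $s$. Let $x\in B(x_\iota^*,2\varrho_\iota)$, where $\iota\in\{1,2\}$, and put $y(\tau)=x+\xi_\iota(\tau)-x_\iota^*$. For $k\ge n$, (A1)--(A3) and (\ref{rel}) give
\[
\Bigl|\frac d{d\tau}u_k(\tau,y(\tau))\Bigr|\le|\cL_ku_k|+|\dot\xi_\iota-u_{<k}|\,|\nabla u_k|\le C2^{k+n}\varrho_\iota .
\]
Also $|u_k|\le C2^n(2\lambda_+)^{k-n}\varrho_\iota$ along this path. Therefore
\begin{equation}\label{persist}
\begin{split}
|u_{\ge n}(\tau,y(\tau))-u_{\ge n}(t,x)|
&\le C2^n\varrho_\iota\sum_{k\ge0}\min\bigl(2^k\eta,(2\lambda_+)^k\bigr)\\
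&\le C\eta^c\,2^n\varrho_\iota .
\end{split}
\end{equation}

\emph{Step 3: testing the equation.} For $t\le\tau\le t+s$ our test function is
\[
\Theta_\tau=s^{-1}\bigl[(t+s-\tau)\psi^\tau+\Phi^\tau\bigr].
\]
It and its normalized gradient are bounded by $\delta^{-C}\eta^{-1}$. Moreover $\IE_n\Theta_t=\psi$ and $\IE_n\Theta_{t+s}=0$. With $V=U-\dot\xi$, put
\[
\Xi=s(\partial_\tau+U\cdot\nabla)\Theta=-\psi^\tau+(t+s-\tau)V\cdot\nabla\psi^\tau+V\cdot\nabla\Phi^\tau .
\]
By (\ref{rel}), $V$ has normalized size at most $C2^n$ on the support of $\Theta$. Its part $U_{<n}-\dot\xi$ depends only on $\omega_{<n}$, and so does not contribute to $\IE_n[V\cdot\nabla\Phi^\tau]$. Thus (\ref{corr}) and (\ref{persist}) give the first two of the relations
\[
|\Xi|\le\delta^{-C},\qquad|\IE_n\Xi|\le\delta^{-C}\eta^c,\qquad\int\IE_n\Xi\,dz=0 .
\]
The third holds because $U$ is divergence free and $\int\IE_n\Theta_\tau\,dz=0$ for all $\tau$.

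Write $\{g\}=|Q|^{-1}\IE_n\int g\,dz$. The function $\Theta$ depends only on $\omega_{\le j}$, so (\ref{eq}) with $l=j+1$ gives
\[
\{f_\tau\Theta_\tau\}\Big|_{t}^{t+s}=\fint_t^{t+s}\{f\,\Xi\}\,d\tau-\int_t^{t+s}\Bigl\{\frac\kappa2\nabla f\cdot\nabla\Theta+R_{j+1}\Theta\Bigr\}d\tau .
\]
Split $f=G+(f-G)$. The left side equals $-\{G_t\psi\}$, up to an error $\delta^{-C}\eta^{-1}\bar b$. The last integral is also at most $\delta^{-C}\eta^{-1}\bar b$, because $\kappa2^{-n}/\varrho_\iota\le\sqrt{\kappa2^{-n}}$. Finally, since $\IE_n\Xi$ has integral zero,
\[
\{f\,\Xi\}=\{(f-G)\,\Xi\}+\bigl\{\bigl(G-M_nf(\xi(\tau))\bigr)\,\IE_n\Xi\bigr\}.
\]
This is at most $\delta^{-C}(b(\tau)+\eta^ce(\tau))$ in absolute value. We have proved (\ref{claim}).

\emph{Step 4: integration.} Sum (\ref{claim}) over $i$. The error in Proposition \ref{div} has integral zero, so
\[
\Bigl|\fint_{Q'}G_t-\fint_QG_t\Bigr|\le C\delta^{1/4}e(t)+\delta^{-C}\bigl(\eta^c\,\bar e+\eta^{-1}\bar b\bigr).
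\]
The right side does not depend on $Q'$. We may therefore take $Q'=Q_{n+1}(z^*)$, although this box depends on $\omega_n$. The difference of averages then equals $(M_{n+1}-M_n)f_t-M_{n+1}(f_t-G_t)$ at $z^*$, and $\|M_{n+1}(f-G)\|\le Cb_n(f)$.

The map $z^*\mapsto\xi(\tau)$ preserves volume. Also $\|P_kf\|\le\|f-\IE_nf\|$ for $k\ge n$. With (\ref{fub}) these facts give
\[
\IE\int e(\tau)^2dz^*\le e_n(f_\tau)^2,\qquad\IE\int b(\tau)^2dz^*\le C4^mb_n(f_\tau)^2 .
\]
Now square, and integrate over $z^*$, $\omega$ and $t\in[t_1,t_2]$. Choosing $\delta=c\ep^4$, and $\eta$ a large power of $\delta$, completes the proof.
\end{proof}

\subsection{Spreading of the pair density}

Let $\kappa>0$. Fix $n\geq0$ and $\rho>0$, and let $A=\{\rho\le\rho_n(0)<2\rho\}$, an event determined by $\omega_{<n}$. Switch off the clocks of the generations below $n_0=n$. Start $(X_0,\omega(0))$ from the measure $1_{B(0,\rho)}dx\otimes1_A\mu$, and put $Y_0=X_0+x_0$.

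\begin{prop}\label{nash}
For $t>0$ the law of $(X_t,Y_t,\omega(t))$ has a density $f_t$, and
\[
\|f_t\|^2\le C\max\bigl(1,(2^nt)^{-C}\bigr)\,\mu(A).
\]
\end{prop}

\begin{proof}
Assume $\mu(A)>0$. It suffices to prove the bound when $x_0$ is random, independent of the rest, with an arbitrary bounded density. Indeed, for $\kappa>0$ the transition probabilities are continuous in the starting point, and the bound passes to weak limits. Then $f_0\in\cH$ and $\int f_0\,dx_1\le1$. By incompressibility, $\int f_t\,dx_1\le1$ for all $t$.

Let $\xi(t)$ be the trajectory of $u_{<n}$ from $0$. Put $\varkappa=\sqrt{\kappa2^{-n}}\le2\rho$ and $W=2^{n/2}\sup_{t\le2^{-n}}|w_1(t)|$. By (A3), (\ref{rel}) and Gronwall's inequality,
\begin{equation}\label{stay}
|X_t-\xi(t)|\le e^{C2^nt}(\rho+\varkappa W),\qquad t\le2^{-n}.
\end{equation}
Choose $c_0$ so small that, for $t\le c_02^{-n}$, the exponential is at most $2$ and $\rho_n(t,\xi(t))\ge3\rho/4$. If $\varkappa W\le\rho$, then $\rho_n(t,X_t)\ge\rho/4$. Otherwise $\rho_n\ge\varkappa\ge\rho/W$. So in both cases $\rho_n(t,X_t)\ge\rho/(4+W)$.

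The bound on the marginal gives $M_lf_t(z)\le C\rho_l(x_1)^{-d}$. Hence, for $l\ge n$ and $t\le c_02^{-n}$,
\begin{equation}\label{low}
\|M_lf_t\|^2\le C\,\IE\int\rho_l(x_1)^{-d}f_t\,dz\le C\lambda_-^{-d(l-n)}\mu(A)=:m_l^2 .
\end{equation}

Now let $h=2^{-l}$ and $t+2h\le c_02^{-n}$. Put $\Delta=\|f_t\|^2-\|f_{t+2h}\|^2$. For $k\ge l$, Proposition \ref{key}, (\ref{energy}) and (\ref{bn}) give
\[
\fint_t^{t+h}\|(M_{k+1}-M_k)f_\tau\|^2d\tau\le2\ep^2\|f_t\|^2+C\ep^{-C_1}2^{l-k}\Delta .
\]
Take $\ep=\ep_02^{-(k-l)/(2C_1)}$ with $\ep_0$ small, and sum the square roots over $k\ge l$. Since $M_kf\to f$ and $\|f_\tau\|$ is nonincreasing,
\[
\|f_{t+2h}\|\le m_l+\tfrac14\|f_t\|+C\Delta^{1/2}.
\]
If $\|f_t\|\ge4m_l$, the ratio $y=\|f_{t+2h}\|/\|f_t\|$ thus satisfies $y\le\frac12+C\sqrt{1-y^2}$. This forces $y\le1-c$.

The ratio $m_{l+1}/m_l$ is constant. So the norm falls from $4m_{l+1}$ to $4m_l$ within time $C2^{-l}$. It starts below $4m_{l'}$ for some large $l'$. Summing the times, we find that $\|f_t\|\le4m_l$ at $t=C_22^{-l}$, provided $C_22^{-l}\le c_02^{-n}$. The proposition follows because the norm is nonincreasing.
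\end{proof}

We return to the original process, with all clocks running and $X_0=0$. In the next statement $\rho_n$ is evaluated at the origin at time zero.

\begin{prop}\label{escape}
There are $c,\Lambda>0$ with the following property. If $2^{-n-1}\le t\le2^{-n}$, $\rho>0$, and $E\subset\IR^d$ is a Borel set with $|E|\le c\rho^d$, then
\[
\IP\bigl(x(t)\notin E,\ |x(t)|\le\Lambda(\rho+|x_0|),\ \rho/2\le\rho_n\le4\rho\bigr)\ge c\,\IP(\rho\le\rho_n<2\rho).
\]
\end{prop}

\begin{proof}
Consider first the setting of Proposition \ref{nash}, where the total mass is $\mathfrak m=|B(0,\rho)|\,\mu(A)$. By (\ref{stay}) and its analogue for $Y$, we can fix $\Lambda$ so that
\[
|X_t-\xi(t)|\le\Lambda\rho/2,\qquad|Y_t-\xi(t)|\le\Lambda(\rho+|x_0|)/2
\]
outside a set of mass $\mathfrak m/4$. Both $1_A(\omega(0))$ and $\xi(t)$ are functions of $\omega_{<n}(t)$, because the first $n$ generations follow an invertible flow. By the Cauchy--Schwarz inequality, the mass on which $|X_t-\xi(t)|\le\Lambda\rho/2$ and $x(t)\in E$ is at most
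\[
C\|f_t\|\bigl(\mu(A)\,(\Lambda\rho)^d|E|\bigr)^{1/2}.
\]
This is below $\mathfrak m/4$ if $c$ is small. So the first two conditions in the statement hold on mass at least $\mathfrak m/2$.

In the original process the first $n$ clocks stay silent up to time $t$ with probability at least $e^{-a}$, independently of $\omega(0)$. On $A$ we have $\rho/2\le\rho_n(x)\le4\rho$ for every $x\in B(0,\rho)$. The claimed inequality thus holds on average over starting points $x\in B(0,\rho)$, with $\rho_n$ on its left side evaluated at $x$. By homogeneity that side does not depend on $x$.
\end{proof}

\subsection{The moments}

Apply Proposition \ref{escape} with $E$ a ball of radius $c\rho$ about the origin. Multiply by $\rho^p$ and sum over $\rho\in2^{\mathbb Z}$. The events $\{\rho/2\le\rho_n\le4\rho\}$ have bounded overlap, so
\begin{equation}\label{lower}
\IE|x(t)|^p\ge c\,\IE\rho_n^p\asymp(\kappa t)^{p/2}+\IE\, r_n^p .
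\end{equation}

Next put
\[
H=2^n\int_0^t\bigl[r_n(s,X_s)+r_n(s,Y_s)\bigr]ds+\sqrt\kappa\,\sup_{s\le t}|w_2(s)-w_1(s)| .
\]
By (\ref{lip}) and Gronwall's inequality, used forward and backward in time,
\[
|x(t)|\le C(|x_0|+H),\qquad|x_0|\le C(|x(t)|+H).
\]
Let $\mathsf p_s(x,y)$ be the transition density of one tracer in a given flow. Homogeneity and incompressibility give
\[
\IE\int\mathsf p_s(0,y)\,r_n(s,y)^p\,dy=\IE\int\mathsf p_s(-y,0)\,r_n(s,0)^p\,dy=\IE\, r_n^p .
\]
So $\IE H^p\le C\,\IE\rho_n^p$ by Minkowski's inequality. This gives the upper bound in Theorem \ref{thm1}. With (\ref{lower}) it also gives $|x_0|^p\le C\,\IE|x(t)|^p$, which completes the lower bound. \qed

\section{Proof of Theorem \ref{thm2}}

In this section $r_n=r_n(0)$. Let $n(r)=\min\{n:r_n\le r\}$. This is a bounded stopping time for the filtration generated by the $\omega_{<n}$. For $r<r_0$ we have $\lambda_-r\le r_{n(r)}\le r$.

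\begin{prop}\label{euler}
For $q\ge1$ and $0<|x|<r_0$, $\ S_q(x)\asymp|x|^q\,\IE\,2^{qn(|x|)}$.
\end{prop}

\begin{proof}
Write $\delta v=v(x)-v(0)$. Applying (\ref{rel}) with $n=n(|x|)$ gives $|\delta u|\le C2^{n(|x|)}|x|$, which is the upper bound.

For the lower bound let $\nu=n(|x|/2K)\ge n(|x|)$. Since $\delta u_{<k}=\IE_k\delta u$, optional stopping at $\nu$ and $\nu+1$ gives $\IE|\delta u_\nu|^q\le2^qS_q(x)$. On $\{\nu=k\}$ we have $|x|>Kr_k$. So (A2) and (A4) give
\[
K2^kr_k\,\IE_k|\delta u_k|\ge\bigl|\IE_k[\delta u_k\cdot u_k(0)]\bigr|=\IE_k|u_k(0)|^2\ge c4^kr_k^2 .
\]
Thus $\IE_k|\delta u_k|^q\ge c\,2^{qk}|x|^q$ on that event. Sum over $k$.
\end{proof}

For $p>0$ let $\beta(p)=\liminf_n(-n^{-1}\log_2\IE\, r_n^p)$. By (A1), $\beta(p)>p$. By Theorem \ref{thm1}, $\alpha_p=\beta(p)$ for $p\ge1$. We show that
\begin{equation}\label{dual}
q-\zeta_q=p\qquad\hbox{whenever}\quad p>0\ \hbox{ and }\ q=\beta(p)\ge1 .
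\end{equation}
For every $p'>0$,
\[
\int_0^{r_0}\IE\,2^{qn(r)}\,r^{p'-1}dr=\frac1{p'}\sum_{n\ge1}2^{qn}\,\IE\bigl(r_{n-1}^{p'}-r_n^{p'}\bigr)\asymp\sum_{n\ge1}2^{qn}\,\IE\, r_n^{p'} .
\]
The function $\IE\,2^{qn(r)}$ is monotone in $r$. So by Proposition \ref{euler} the integral converges for $p'>q-\zeta_q$ and diverges for $p'<q-\zeta_q$. On the other hand, $\limsup_n n^{-1}\log(2^{qn}\IE\, r_n^p)=0$ and $r_n\le r_0\lambda_+^n$. So the series converges for $p'>p$ and diverges for $p'<p$. This proves (\ref{dual}).

Since $n(r)\ge c\log(r_0/r)$, Proposition \ref{euler} shows that $q-\zeta_q$ is strictly increasing in $q$. Part (i) follows.

In part (ii), $2^{qn}r_n^p$ is a martingale. Hence $\IE\, r_n^p=r_0^p2^{-qn}$, and Theorem \ref{thm1} gives $D_p(t)\asymp t^q$. Optional stopping at $n(r)$ gives $\IE\,2^{qn(r)}\asymp r^{-p}$, so $S_q(x)\asymp|x|^{q-p}$. Corollary \ref{cor1} is the case $p=2$, $q=3$, combined with Theorem \ref{thm1}. \qed

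\section{Proof of Theorem \ref{thm3}}

In this section $n_0=0$.

\subsection{Energy identity}

The scalar dissipates anomalously. The next proposition says that its conditional two-point function does not.

\begin{prop}\label{ident}
Every finite-energy solution with $\kappa=0$ satisfies (\ref{energy}) with equality. In particular, it is determined by $f_0$.
\end{prop}

\begin{proof}
\emph{Step 1: regularity.} In this step constants may depend on $f$. Let $\mathsf d_n$, $\mathsf e_n$, $\mathsf b_n$ be the norms in $L^2(e^{-t}dt)$ of $\|(M_{n+1}-M_n)f_t\|$, $e_n(f_t)$ and $b_n(f_t)$. Then $\mathsf e_n$ is bounded, and $\sum2^n\mathsf b_n^2<\infty$ by (\ref{bn}). We claim that
\begin{equation}\label{besov}
\sum_n2^n\mathsf e_n^2<\infty .
\end{equation}

For $m\ge2$ we have
\begin{equation}\label{rec}
\mathsf d_n\le C\ep\,\mathsf e_n+\ep^{-C}\mathsf b_n,\qquad
\mathsf e_{n+m}\le C\sum_{k\ge n}\mathsf d_k+C\lambda_+^{m/2}\mathsf e_n .
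\end{equation}
The first inequality follows from Proposition \ref{key}. For the second, replace $M_{n+m}f(z)$ by $M_nf(z)$ in the definition of $e_{n+m}(f)$. By Jensen's inequality this costs only a constant factor. For $z'\in3Q_{n+m}(z)$ write
\[
f(z')-M_nf(z)=(f-M_nf)(z')+\bigl(M_nf(z')-M_nf(z)\bigr).
\]
The first term gives the sum of the $\mathsf d_k$, by (\ref{fub}). The boxes $Q_n(z')$ and $Q_n(z)$ lie in $3Q_n(z)$, and their symmetric difference has relative volume at most $C\lambda_+^m$. By the Cauchy--Schwarz inequality the second term gives $C\lambda_+^{m/2}\mathsf e_n$.

Taking $\ep$ to be a small power of $2^{-n}$ in (\ref{rec}) shows that $\mathsf d_n$ decays geometrically. Taking $m=n$ and $m=n+1$ then shows that $\mathsf e_n\le C2^{-2\gamma n}$ for some $\gamma\in(0,1/2)$.

For $B\ge1$ let $v_n=\min(2^{n/2},B2^{\gamma n})$. Then $v\mathsf e\in\ell^2$ and $2^\gamma\le v_{n+1}/v_n\le2^{1/2}$. By (\ref{rec}) and Young's inequality, uniformly in $B$,
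\[
\|v\mathsf e\|_{\ell^2}\le C_{m,\ep}+C\bigl(2^{m/2}\ep+(2\lambda_+)^{m/2}\bigr)\|v\mathsf e\|_{\ell^2}.
\]
Choose $m$ large and then $\ep$ small, and absorb the last term. Letting $B\to\infty$ proves (\ref{besov}).

\emph{Step 2: the flux.} We again compose with $\sigma_t$, drop the tildes and put $G=\IE_nf$. Let $\phi$ be a smooth probability density supported in $B(0,1/2)$ and positive on $\{|x|\le1/4\}$. For $y=(y_1,y_2)$ define
\[
\varphi(y,z)=\prod_{i=1}^2r_n(x_i)^{-d}\,\phi\Bigl(\frac{y_i-x_i}{r_n(x_i)}\Bigr),\qquad
\pi(y)=\int\varphi\,dz,\qquad\bar G(y)=\frac1{\pi(y)}\int\varphi\,G\,dz .
\]
Then $\int\varphi\,dy=1$ and $\pi\asymp1$. Put $\cQ_n=\IE\int\pi\bar G^2dy$. We have
\begin{equation}\label{Q}
0\le\|f\|^2-\cQ_n=\|f-G\|^2+\IE\iint\varphi\,\bigl(G(z)-\bar G(y)\bigr)^2\le Ce_n(f)^2 .
\end{equation}

Let $\dot\varphi=(\partial_t+U_{<n}(y)\cdot\nabla_y+U_{<n}(z)\cdot\nabla_z)\varphi$. By (A3) and (\ref{lip}),
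\[
|\dot\varphi|+|U_{\ge n}(z)\cdot\nabla_z\varphi|\le C2^n\,|Q_n(y)|^{-1}1_{z\in Q_n(y)} .
\]
Both $\dot\varphi$ and $\nabla_z\varphi$ have integral zero in $y$. With $\cL=\partial_t+U_{<n}(y)\cdot\nabla_y$, equation (\ref{eq}) for $l=n$ gives
\[
\cL\pi=\int\dot\varphi\,dz,\qquad
\cL(\pi\bar G)=\int\Bigl(\dot\varphi\,G+\nabla_z\varphi\cdot\IE_n[U_{\ge n}(f-G)]-\varphi R_n\Bigr)dz .
\]
Now $d\cQ_n/dt=\IE\int\bigl(2\bar G\,\cL(\pi\bar G)-\bar G^2\cL\pi\bigr)dy$. Using the integrals in $y$ just noted, we get
\begin{align*}
\frac{d\cQ_n}{dt}+2\lan G,R_n\ran=\IE\iint\Bigl[&-\dot\varphi\,(\bar G-G)^2\\
&+2(\bar G-G)\bigl((f-G)\,U_{\ge n}\cdot\nabla_z\varphi-\varphi R_n\bigr)\Bigr]dy\,dz .
\end{align*}
Since $\|R_n\|^2\le C2^n\cE(f)$, the right side is bounded in absolute value by
\[
C2^ne_n(f)^2+C2^{n/2}e_n(f)\,\cE(f)^{1/2}.
\]
By (\ref{besov}), its integral over $[0,t]$ tends to zero as $n\to\infty$. In the original variables, $2\lan G,R_n\ran=2\sum_{k<n}a_k\|\IE_nP_kf\|^2$, which increases to $\cE(f)$. By (\ref{Q}), $\cQ_n\to\|f\|^2$ at every time. This proves the identity. Uniqueness follows on applying it to a difference of two solutions.
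\end{proof}

\subsection{Identification of the limit}

Take $f_0=T_0\otimes T_0$ in Section 3, so that
\[
f_t=\IE\bigl[T_t^{N_1,\kappa_1}\otimes T_t^{N_2,\kappa_2}\,\big|\,\omega(t)\bigr].
\]
Let both $(N_i,\kappa_i)$ tend to $(\infty,0)$. By (\ref{eq}), for each $l$ the functions $\IE_l\tilde f_t$ are uniformly Lipschitz in $t$ with values in $L^2(\mu;H^{-2})$. So along a subsequence $f_t$ converges weakly in $\cH$ for every $t$.

By Proposition \ref{semi}, the limit $\bar f$ is a finite-energy solution with $\kappa=0$. By Proposition \ref{ident} it does not depend on the subsequence. Moreover
\[
\limsup\|f_t\|^2\le\|f_0\|^2-\int_0^t\cE(\bar f_s)\,ds=\|\bar f_t\|^2,
\]
so the convergence is strong. Expanding the tensor square into four terms, we obtain
\begin{equation}\label{cauchy}
\bigl\|\IE\bigl[(T_t^{N_1,\kappa_1}-T_t^{N_2,\kappa_2})^{\otimes2}\,\big|\,\omega(t)\bigr]\bigr\|\to0 .
\end{equation}
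Testing with $\theta\otimes\theta$ shows that $\lan T_t^{N,\kappa},\theta\ran$ is Cauchy in $L^2(\IP)$. Since $\|T_t^{N,\kappa}\|_2\le\|T_0\|_2$, this defines $T_t$ and proves part (i).

\subsection{Strong convergence and dissipation}

Let $x^*(t)$ be the separation in the reversed field, with $x_0=0$. Represent $T^\kappa_t$ by backward trajectories, as in the fluctuation-dissipation relation of \cite{DE}. By homogeneity,
\begin{equation}\label{fdr}
\IE\|T_t^\kappa\|_2^2=\int|\hat T_0(k)|^2\,\IE\cos\bigl(k\cdot x^*(t)\bigr)\,dk ,
\end{equation}
where the Fourier transform is unitary. Since $u$ is bounded, the right side is equicontinuous in $t$ for $\kappa\le1$.

By density it suffices to prove part (ii) for $T_0\in C_c^\infty$. Fix $t\geq 0$ and $s>0$. Let $\cK$ be the solution operator of (\ref{ad}), with $N=\infty$, from time $t$ to time $t+s$. Put
\[
h=T_t^\kappa-T_t,\qquad g=\IE[h\otimes h\mid\omega(t)].
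\]
By (\ref{cauchy}), part (i) and weak lower semicontinuity, $\|g\|\to0$ as $\kappa\to0$.

Let $B$ be any ball of radius $\rho_0=r_0+\sqrt\kappa$. The Markov property of $\omega$ at time $t$ gives
\[
\IE\int_B(\cK h)^2dx=\lan g,f_s^*\ran .
\]
Here $f_s^*$ is the density of Proposition \ref{nash} for the reversed field, with $n=0$, $x_0=0$ and the ball $B$. The center of the ball plays no role in that proposition, so $\|f_s^*\|$ is bounded uniformly in $\kappa$. Hence the left side tends to zero.

Because $u$ is bounded, $\|\cK h\|_\infty$ and $\IE\int|x|\,|\cK h|\,dx$ are bounded uniformly in $\kappa\le1$. It follows that $\IE\|\cK h\|_2^2\to0$ as $\kappa\to0$.

For $\theta\in C_c^\infty$ and $\kappa\le1$ we have $\|\cK\theta-\theta\|_2\le C_\theta s$. By density and dominated convergence, $\IE\|\cK T_t-T_t\|_2^2\to0$ as $s\to0$, uniformly in $\kappa\le1$. Since $T^\kappa_{t+s}=\cK h+\cK T_t$, we conclude that
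\[
\lim_{s\to0}\,\limsup_{\kappa\to0}\,\IE\|T_{t+s}^\kappa-T_t\|_2^2=0 .
\]
The equicontinuity in (\ref{fdr}) now gives $\IE\|T_t^\kappa\|_2^2\to\IE\|T_t\|_2^2$. Together with part (i), this proves part (ii).

The law of $x^*(t)$ is symmetric, and its moments are bounded uniformly in $\kappa\le1$. So its characteristic functions $\IE\cos(k\cdot x^*(t))$ are even and equicontinuous in $k$. By part (ii) and (\ref{fdr}), their integrals against every even, nonnegative, integrable function converge. Hence they converge pointwise, and $x^*(t)$ converges in law with all its moments. Exchanging the roles of $u$ and the reversed field gives the last assertion of Theorem \ref{thm3}. \qed

\begin{proof}[Proof of Corollary \ref{cor2}]
The equality follows from part (ii) and the energy identity for (\ref{ad}). For $k\ne0$ and small $\eta>0$, the set
\[
E=\bigl\{|y|\le\Lambda\rho:\ 1-\cos(k\cdot y)\le\eta\min(1,|k|^2\rho^2)\bigr\}
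\]
is covered by parallel slabs of total width $C\sqrt\eta\,\rho$. Thus $|E|\le C\sqrt\eta\,\rho^d$. Fix $\eta$ so small that Proposition \ref{escape} applies to $E$ for the reversed field, and sum over dyadic $\rho$. By (\ref{fdr}), and by Theorem \ref{thm1} for the upper bound,
\[
c\int|\hat T_0|^2\,\IE\min(1,|k|^2r_n^2)\,dk\le\|T_0\|_2^2-\IE\|T_t\|_2^2\le C\,\IE\, r_n^2\,\|\nabla T_0\|_2^2
\]
for $2^{-n-1}\le t\le2^{-n}$. The middle term is therefore positive for $t\le1$, and by monotonicity for all $t>0$. Since $r_n\le r_0\lambda_+^n$, the two bounds are comparable for $T_0\in H^1$ once $n$ is large.
\end{proof}

\section{Proof of Theorem \ref{thm4}}

\subsection{The eddies}

We use Poisson clouds of eddies, as in \cite{Ca}, and move their centers by the rule of \cite{FM}. Give $\IR^d\times(0,\infty)$ the hyperbolic metric, whose distance satisfies
\begin{equation}\label{hyp}
\sinh^2\tfrac12\dist\bigl((x,\ell),(x',\ell')\bigr)=\frac{|x-x'|^2+(\ell-\ell')^2}{4\ell\ell'} .
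\end{equation}
Let $\omega_n$ be a Poisson process whose intensity is the hyperbolic volume $\ell^{-d-1}dx\,d\ell$. A point $e=(x_e,\ell_e)$ is an eddy with center $x_e$ and radius $\ell_e$.

Fix a nonzero divergence-free field $v\in C_c^\infty(B(0,1))$. Mark each eddy with $v_e=\pm Ov(O^{-1}\cdot)$, using independent fair signs and independent Haar orthogonal matrices $O$. To damp crowded eddies put
\[
c_e=\min\bigl(1,\dist(e,\omega_n\setminus\{e\})\bigr)^{d+1}.
\]
The eddies are the centers of disjoint hyperbolic balls, of radius at most $1/2$ and volume at least $c\,c_e$. So the sum of the $c_e$ over any ball of bounded radius is bounded.

The sizes $r_n$, with $r_0=1$, are chosen in Sections 7.2 and 7.3. They will satisfy (A1) with $|\nabla r_n|\le1$. Fix a nonzero Lipschitz function $\chi\ge0$ with compact support in $(0,1/4)$, and put
\[
u_n(x)=2^n\sum_{e\in\omega_n}c_e\,\chi\Bigl(\frac{\ell_e}{r_n(x_e)}\Bigr)\,\ell_e\,v_e\Bigl(\frac{x-x_e}{\ell_e}\Bigr).
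\]
An eddy that contributes at $x$ has $|x-x_e|\le\ell_e\asymp r_n(x_e)\asymp r_n(x)$. It therefore lies within bounded distance of $(x,r_n(x))$, which gives (A2).

The random signs give the first and the last condition in (A4). By Mecke's formula and the homogeneity of hyperbolic space,
\[
\IE_n[u_n(x)^{\otimes2}]=c\,4^n\int_{|y|\le1}\IE[v_e(y)^{\otimes2}]\int_0^\infty\chi\Bigl(\frac\ell{r_n(x-\ell y)}\Bigr)^2\ell\,d\ell\,dy .
\]
As $\ell$ runs over $[0,r_n(x)/3]$, the argument of $\chi$ runs from $0$ to at least $1/4$, with Lipschitz constant $C/r_n(x)$. So the inner integral is at least $c\,r_n(x)^2$. By isotropy, $\int\IE[v_e(y)^{\otimes2}]\,dy$ is a positive multiple of $\mathbb I$. This completes (A4).

Under the flow $\sigma_t$, the centers of generation $n$ move with velocity $u_{<n}$, while radii and marks stay fixed. This defines $\sigma_t$ by induction on $n$. Given $\omega_{<n}$, the centers are moved by a volume-preserving homeomorphism, which preserves the Poisson law. Hence $\sigma_t$ preserves $\mu$. The construction commutes with Euclidean motions, so the field is homogeneous and isotropic.

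The Euclidean distance between two points moved by $u_{<n}$ changes at a logarithmic rate of at most $C2^n$. At fixed heights, (\ref{hyp}) then gives
\begin{equation}\label{drift}
\Bigl|\frac d{dt}\dist\Bigr|\le C2^n\min(1,\dist).
\end{equation}
In particular $|\dot c_e|\le C2^nc_e$. Suppose that $|\cL_nr_n|\le C2^nr_n$. Then the factors $\chi$ and $v_e$ in $u_n$ also change at rate at most $C2^n$ along trajectories of $u_{<n}$, and so $|\cL_nu_n|\le C4^nr_n$. It remains to choose sizes that satisfy (A1) and this bound on $\cL_nr_n$.

\subsection{Part (i)}

Let $Z$ be the distance from a fixed point to the Poisson cloud. Its law does not depend on the point. Put
\[
\lambda(s)=2^{-3/2}\,\frac{e^{\min(s,1)/4}}{\bigl(\IE\,e^{\min(Z,1)/2}\bigr)^{1/2}},\qquad
r_{n+1}(x)=r_n(x)\,\lambda\bigl(\dist((x,r_n(x)),\omega_n)\bigr).
\]
Then $\lambda\le2^{-3/2}e^{1/4}<1/2$, $\lambda$ is bounded below, and $\log\lambda$ is $\frac14$-Lipschitz. The distance to a set is $1$-Lipschitz in the hyperbolic metric. Hence
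\[
|\nabla r_{n+1}|\le\tfrac12\bigl(\tfrac54|\nabla r_n|+\tfrac14\bigr),
\]
and $|\nabla r_n|\le1$ by induction. Similarly, (\ref{drift}) and the bound $|u_n\cdot\nabla\log r_{n+1}|\le C2^n$ give
\[
|\cL_{n+1}\log r_{n+1}|\le\tfrac54|\cL_n\log r_n|+C2^n .
\]
Since $5/4<2$, we get $|\cL_n\log r_n|\le C2^n$. The field is admissible.

Given $\omega_{<n}$, the multiplier $r_{n+1}(x)/r_n(x)$ has the law of $\lambda(Z)$. So Theorem \ref{thm2}(ii) applies to every $p\geq1$, with $\alpha_p=-\log_2\IE\,\lambda(Z)^p$. This function is strictly concave because $\lambda(Z)$ is not constant. Finally $\IE\,\lambda(Z)^2=1/8$, so Corollary \ref{cor1} applies.

\subsection{Part (ii)}

Let $\alpha(\cdot)$ be the inverse of the function $q\mapsto q-\zeta(q)$. It is concave, with $\alpha(0)=0$ and slopes in some interval $[\gamma_-,\gamma_+]\subset(1,\infty)$. Put
\[
I(\gamma)=\sup_{p\ge0}\bigl(\alpha(p)-p\gamma\bigr).
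\]
This function is nonincreasing and right-continuous. It is infinite for $\gamma<\gamma_-$ and zero for $\gamma\ge\gamma_+$. So $2^{-I}$ is the distribution function of a law on $[\gamma_-,\gamma_+]$.

Add to $\omega_n$ an independent variable $\gamma_n$ with this law, and let $\sigma_t$ leave it fixed. Put
\[
r_{n+1}=r_n\,2^{-\max(\gamma_0,\dots,\gamma_n)} .
\]
These sizes are constant in space and along $\sigma_t$, so the field is admissible.

Let $p>0$, and let $\gamma$ be a slope of $\alpha$ at $p$. The event that $\gamma_0,\dots,\gamma_{n-1}\le\gamma$ gives
\[
\IE\, r_n^p\ge2^{-n(p\gamma+I(\gamma))}=2^{-n\alpha(p)} .
\]
For the upper bound, round the $n$ running maxima up to a grid of mesh $\eta$. The rounded sequence $(\bar\gamma_k)$ is nondecreasing, so it takes at most $(n+1)^{C/\eta}$ values. Each value has probability at most $\prod_k2^{-I(\bar\gamma_k)}$. Since $p\bar\gamma_k+I(\bar\gamma_k)\ge\alpha(p)$,
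\[
\IE\, r_n^p\le(n+1)^{C/\eta}\,2^{np\eta}\,2^{-n\alpha(p)} .
\]
As $\eta$ is arbitrary, $\beta(p)=\alpha(p)$ for all $p>0$. By (\ref{dual}), $\zeta_q=\zeta(q)$ for all $q\ge1$. \qed

\begin{thebibliography}{99}

\bibitem{AAMN} D. Albritton, S. Armstrong, J.-C. Mourrat and M. Novack, Variational methods for the kinetic Fokker--Planck equation, \emph{Anal. PDE} 17 (2024).

\bibitem{AV} S. Armstrong and V. Vicol, Anomalous diffusion by fractal homogenization, \emph{Ann. PDE} 11 (2025).

\bibitem{BCCV} G. Boffetta, A. Celani, A. Crisanti and A. Vulpiani, Pair dispersion in synthetic fully developed turbulence, \emph{Phys. Rev. E} 60 (1999).

\bibitem{Ca} M. \c{C}a\u{g}lar, Velocity fields with power-law spectra for modeling turbulent flows, \emph{Appl. Math. Model.} 31 (2007).

\bibitem{CCFS} A. Cheskidov, P. Constantin, S. Friedlander and R. Shvydkoy, Energy conservation and Onsager's conjecture for the Euler equations, \emph{Nonlinearity} 21 (2008).

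\bibitem{CCS} M. Colombo, G. Crippa and M. Sorella, Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence, \emph{Ann. PDE} 9 (2023).

\bibitem{CT} A. L. P. Considera and S. Thalabard, Transport in multifractal Kraichnan flows: from turbulence to Liouville quantum gravity, arXiv:2503.18851.

\bibitem{CET} P. Constantin, W. E and E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994).

\bibitem{DMS} J. Dolbeault, C. Mouhot and C. Schmeiser, Hypocoercivity for linear kinetic equations conserving mass, \emph{Trans. Amer. Math. Soc.} 367 (2015).

\bibitem{DE} T. D. Drivas and G. L. Eyink, A Lagrangian fluctuation-dissipation relation for scalar turbulence, Part I, \emph{J. Fluid Mech.} 829 (2017).

\bibitem{DGP} T. D. Drivas, L. Galeati and U. Pappalettera, Anomalous dissipation and regularization in isotropic Gaussian turbulence, arXiv:2509.10211.

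\bibitem{Fa} A. C. Fannjiang, Invariance principle for inertial-scale behavior of scalar fields in Kolmogorov-type turbulence, \emph{Physica D} 179 (2003).

\bibitem{FM} C. Fefferman and S. Mayboroda, Richardson dispersion and anomalous dissipation for the random velocity model with controlled sweeping, arXiv:2611.07694.

\bibitem{Fr} U. Frisch, \emph{Turbulence: The Legacy of A. N. Kolmogorov}, Cambridge University Press, 1995.

\bibitem{HR} E. Hess-Childs and K. Rowan, Turbulent and intermittent phenomena in a universal total anomalous dissipator, arXiv:2508.00115.

\bibitem{JM} R. Jimenez, S. Mayboroda, C. De Lellis, D. N. Spergel and M. Engelstein, Eddies that ride the flow: a model of turbulence with Richardson dispersion and anomalous dissipation, arXiv:2611.07121.

\bibitem{Ku} H. J. Kushner, \emph{Approximation and Weak Convergence Methods for Random Processes}, MIT Press, 1984.

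\bibitem{LR} Y. Le Jan and O. Raimond, Integration of Brownian vector fields, \emph{Ann. Probab.} 30 (2002).

\bibitem{LP} E. Luongo and U. Pappalettera, Transport by rough Ornstein--Uhlenbeck flows: well-posedness and turbulent properties, arXiv:2612.40727.

\bibitem{Na} J. Nash, Continuity of solutions of parabolic and elliptic equations, \emph{Amer. J. Math.} 80 (1958).

\bibitem{No} E. A. Novikov, Two-particle description of turbulence, Markov property, and intermittency, \emph{Phys. Fluids A} 1 (1989).

\bibitem{Ri} L. F. Richardson, Atmospheric diffusion shown on a distance-neighbour graph, \emph{Proc. Roy. Soc. London A} 110 (1926).

\bibitem{SL} Z.-S. She and E. L\'ev\^eque, Universal scaling laws in fully developed turbulence, \emph{Phys. Rev. Lett.} 72 (1994).

\end{thebibliography}

\end{document}
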